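\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsfonts,amsthm,times}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newcommand{\ii}{{\rm i}}
\newcommand{\R}{{\mathbb R}}
\newcommand{\Z}{{\mathbb Z}}
\newcommand{\T}{{\mathbb T}}
\newcommand{\cS}{{\mathcal S}}
\newcommand{\cU}{{\mathcal U}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cX}{{\mathcal X}}
\newcommand{\cA}{{\mathcal A}}
\newcommand{\fh}{{\mathfrak h}}
\newcommand{\fj}{{\mathfrak j}}
\newcommand{\tr}{\operatorname{tr}}
\newcommand{\Op}{\operatorname{Op}}
\newcommand{\HS}{{\rm HS}}
\newcommand{\trho}{\tilde\rho}
\newcommand{\brho}{\bar\rho}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}

\title{Dissipative Transport in an Isolated Chain:\\
Fourier's Law and the Heat Equation}
\author{Claude}
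\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
The nonlinear heat equation is derived from the Schr\"odinger dynamics of an isolated many-body system. The system is a ring of $N$ reservoirs of free fermions, each of length $L$, in which neighbours interact through a thermal contact of small but fixed strength. Initially the reservoirs are in Gibbs states with an arbitrary temperature profile.

We prove that at times $sLN^2$, in the limit $L\to\infty$ followed by $N\to\infty$, the system is in local thermal equilibrium, the energy current obeys Fourier's law with a finite and {\it strictly positive} conductivity, and the temperature solves the heat equation. This holds for all $s>0$ and for temperature differences of any size. The model has no noise, no disorder and no external heat baths.
\end{abstract}

\tableofcontents

\section{Introduction}

\subsection{Description of the problem}

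A contact between two bodies at different temperatures carries a current of heat. For two infinite reservoirs of free fermions with a weak local coupling, Fr\"ohlich, Merkli and Ueltschi [FMU] derived this from quantum mechanics. Building on [BM], they constructed scattering automorphisms and a stationary state by a convergent Dyson series, and they computed the currents; linear response was later established in [JOP]. Infinite reservoirs keep their temperatures forever, and a stationary state describes finite ones only during an intermediate range of times [FMU, Sect.~2.4]. After that the temperatures themselves move. For a long row of bodies in contact, thermodynamics predicts that they obey the {\it heat equation}
\begin{equation}\label{heatT}
c(T)\,\partial_sT=\partial_X\bigl({\sf K}(T)\,\partial_XT\bigr),
\end{equation}
with heat capacity $c$ and conductivity ${\sf K}$. To derive this equation from Hamiltonian dynamics is an old problem; see [BLR].

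Most proofs of Fourier's law concern dynamics with built-in noise, as in [KMP]. Free chains conduct ballistically [AP], and anharmonic crystals have been treated after a closure approximation [BK]. Gaspard and Gilbert [GG] proposed to proceed in two steps, from a row of weakly communicating cells to a mesoscopic model and from there to \eqref{heatT}; the first step is carried out for chaotic cells in [DL]. In [CLO] a linear heat equation is obtained for a harmonic chain driven by a deterministic, but external, chaotic force. For isolated systems, the strongest result known to us is that of Deng, Hani and Ma [DHM]. They pass from hard spheres through the Boltzmann equation to the incompressible Navier--Stokes--Fourier system, in which temperature variations are infinitesimal and the conductivity is constant. In quantum mechanics, diffusion has been derived for one particle in a random potential [ESY]. Theorems on the thermalization of isolated quantum systems, such as [Ta, PC], concern typical late times and give no equation of motion for the temperature.

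In this paper we derive \eqref{heatT} for a ring of $N$ finite reservoirs joined by thermal contacts of the type considered in [FMU]. In spin language the model is an XX chain in which a periodic array of bonds is replaced by Ising bonds. To our knowledge this is the first derivation of a nonlinear heat equation, for temperature differences of order one, from the dynamics of an isolated Hamiltonian system. As in [GG, DHM], there are two limits: the length $L$ of the reservoirs tends to infinity before their number does. The coupling constant stays fixed, and the conductivity contains all orders of perturbation theory.

There are two main difficulties. The first is that every particle returns to the same contacts again and again, while the dynamics retains all the correlations created there. On these time scales the propagator is no longer integrable, so the estimates of [FMU] break down. The second is that the limiting kinetic equation has a collision law which is known only as a power series, and for which we have no maximum principle. Its hydrodynamic limit must be controlled for large data, without an a priori bound that keeps the temperature away from zero.

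\subsection{Contents of paper}

In Section 2 we define the model and state the main result, Theorem \ref{main}. We also introduce the kinetic equation that serves as an intermediate step. In it, particles stream freely, and each contact acts through its many-body scattering automorphism. Interacting defects have been described by such boundary conditions in the physics literature [Ba, DDB].

Section 3 contains the Dyson expansion and a norm bound for sums of fermion fields indexed by graphs. The bound extends a theorem of Mingo and Speicher [MS] on graphs of matrices.

In Section 4 the kinetic equation is derived. Correlations are harmless because particles that leave a contact together do not meet again; technically, this is the strict convexity of the time of flight as a function of the energy. Expanding into trees and then estimating graphs is reminiscent of the analysis of message passing algorithms [DLS, GJKP].

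Section 5 is devoted to a single contact. We prove a quantitative $H$-theorem, using the quantum version of Marton's inequality from [DMTL], and we define the conductivity. We then show that the current is locally close to a gradient plus a time derivative, in the spirit of [Va].

In Section 6 we pass to the heat equation by compensated compactness, a method used for discrete velocity models in [LT].

We close with the formula for the conductivity. Let $M_\beta(E)=(1+e^{\beta E})^{-1}$, and let $1+K_\beta$ be the linearization at $M_\beta$ of the collision law, acting on the difference of the distributions on the two sides of a contact. Then ${\sf K}(T)=\beta^2\kappa(\beta)$, where $\beta=1/T$ and
\begin{equation}\label{kappa}
\kappa(\beta)=\frac1{2\pi}\int_{-2}^2 E\,\bigl[K_\beta(2+K_\beta)^{-1}\partial_\beta M_\beta\bigr](E)\,dE .
\end{equation}
To lowest order in the coupling this is the thermal conductance of one contact between infinite reservoirs. The inverse operator accounts for the effect of the current on the reservoirs, as does the denominator in Landauer's formula [La].

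\section{Chains of reservoirs joined by thermal contacts}

\subsection{The model and the main result}

Reservoir $j\in\Z/N\Z$, $N\ge2$, consists of the sites $x=1,\dots,L-1$. The one-particle space $\fh$ has the orthonormal basis $\delta_{j,x}$, and the one-particle Hamiltonian is
\[
(hu)(j,x)=-u(j,x-1)-u(j,x+1),\qquad u(j,0)=u(j,L)=0 .
\]
A particle of momentum $k\in(0,\pi)$ has energy $E=\varepsilon(k)=-2\cos k$ and speed $v=2\sin k=\sqrt{4-E^2}$. We pass freely between $k$ and $E$. The annihilation operator $a(u)$ is antilinear in $u$, and $a^\#$ stands for $a$ or $a^*$. Let $H^0$ be the second quantization of $h$, let $n_{j,x}$ be the occupation numbers, and set
\begin{equation}
H=H^0+\lambda W,\qquad W=\sum_j\bigl(n_{j,L-1}-\tfrac12\bigr)\bigl(n_{j+1,1}-\tfrac12\bigr).
\end{equation}
The $j$-th term of $W$ is the {\it contact} $j$. It lets energy pass, but not particles. The Heisenberg evolutions generated by $H^0$ and $H$ are $\alpha^0_t$ and $\alpha_t$.

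For $0\le Q\le1$, $\omega_Q$ is the gauge-invariant quasi-free state with
\[
\omega_Q(a^*(u)a(w))=\la w,Qu\ra .
\]
Let $\beta_0$ be a bounded, Riemann integrable function on $\T=\R/\Z$. The {\it initial state} $\omega$ is the product of the Gibbs states of the reservoirs at inverse temperatures $\beta_0(j/N)$ and chemical potential zero. It is quasi-free, with $Q=M_{\beta_0(j/N)}(h)$ on reservoir $j$.

Let $\omega_\beta$ be the Gibbs state of the free chain on $\Z$. Its energy density
\[
e(\beta)=\frac1\pi\int_0^\pi\varepsilon(k)M_\beta(\varepsilon(k))\,dk
\]
has a strictly negative derivative. A {\it local observable} $A$ is an even polynomial in the fields $a_x^\#$, $x\in\Z$. We write $A_{j,x}$ for its translate by $x$, placed in reservoir $j$, and we put $A_{j,x}=0$ if it does not fit. An example is the energy current density ${\mathcal I}=\ii(a_0^*a_2-a_2^*a_0)$.

\begin{theorem}\label{main}
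There is a constant $\lambda_0>0$ such that the following holds for $0<|\lambda|<\lambda_0$. The function $\kappa$ in \eqref{kappa} is continuous and strictly positive on $\R$. For any $\beta_0$ as above, let $\beta(s,X)$ be the weak solution of
\begin{equation}\label{heat}
\partial_s\,e(\beta)+\partial_X\bigl(\kappa(\beta)\,\partial_X\beta\bigr)=0,\qquad\beta(0,\cdot)=\beta_0 .
\end{equation}
\begin{itemize}
\item[(i)] {\rm Local equilibrium.} For every $s>0$ and every local observable $A$,
\[
\lim_{N\to\infty}\lim_{L\to\infty}\frac1{NL}\sum_{j,x}\Bigl|\omega\bigl(\alpha_{sLN^2}(A_{j,x})\bigr)-\omega_{\beta(s,j/N)}(A)\Bigr|=0 .
\]
\item[(ii)] {\rm Fourier's law.} For every $\zeta\in C_c^\infty((0,\infty)\times\T)$,
\[
\lim_{N\to\infty}\lim_{L\to\infty}\int\! ds\,\frac1{NL}\sum_{j,x}\zeta\bigl(s,\tfrac jN\bigr)\,N\,\omega\bigl(\alpha_{sLN^2}({\mathcal I}_{j,x})\bigr)=\iint\zeta\,\kappa(\beta)\,\partial_X\beta\,ds\,dX .
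\]
\end{itemize}
\end{theorem}

A weak solution is a bounded function with $\partial_X\beta\in L^2([0,s]\times\T)$ for all $s$, which satisfies the equation and the initial condition in the sense of distributions. Existence and uniqueness are part of the proof, and the solution is continuous for $s>0$. For positive temperatures, \eqref{heat} is \eqref{heatT}.

\medskip
{\bf Remark}. The constant $\lambda_0$ does not depend on the temperatures. A diagonal argument gives a joint limit in which $L$ grows sufficiently fast with $N$, but we obtain no rate. The limit $N\to\infty$ at fixed $L$ is not treated here.

\subsection{The kinetic equation}

Seen from nearby, a contact joins two half-lines, which we label $-$ (left) and $+$ (right). In the spectral representation of $h$, each half-line is $L^2((-2,2),dE)$, and its end site $f^\pm$ is the function $\sqrt\nu$, where $\nu=v/2\pi$. For this system and small $\lambda$, the {\it scattering automorphism}
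\[
S=\lim_{t\to\infty}\alpha^0_{-t}\alpha_{2t}\alpha^0_{-t}
\]
exists and commutes with $\alpha_t^0$. In the notation of [FMU] it is $\sigma_+\sigma_-^{-1}$; see also Section 3.1.

Let $\rho=(\rho^-,\rho^+)$ be a pair of measurable functions of $E$ with values in $[0,1]$, and let $\omega_\rho$ be the corresponding quasi-free state. The state $\omega_\rho\circ S$ is in general not quasi-free. It is invariant under $\alpha^0_t$ and under the gauge transformations of each half-line, so its two-point function is given by another such pair,
\[
\trho=\cS[\rho].
\]
This defines the {\it collision map} $\cS$. It is weak$^*$ continuous and commutes with the exchange of the two sides. We call $\rho$ {\it symmetric} if $\rho^\pm(-E)=1-\rho^\pm(E)$. The collision map preserves this property, because $a_x\mapsto(-1)^xa_x^*$ commutes with both dynamics.

Let $r_j(\tau,y,E)$ and $l_j(\tau,y,E)$ be the occupations of right- and left-moving particles in reservoir $j$, at position $y\in(0,1)$ and time $\tau$. The {\it kinetic equation} is
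\begin{gather}
(\partial_\tau+v\partial_y)r_j=0,\qquad(\partial_\tau-v\partial_y)l_j=0,\qquad r_j(0)=l_j(0)=M_{\beta_0(j/N)},\nonumber\\
\bigl(l_j(\tau,1,\cdot),\,r_{j+1}(\tau,0,\cdot)\bigr)=\cS[\rho_j(\tau)],\label{kin}
\end{gather}
where $\rho_j(\tau)=(r_j(\tau,1,\cdot),\,l_{j+1}(\tau,0,\cdot))$ is the distribution arriving at contact $j$. Crossing a reservoir takes a time $1/v\ge1/2$. Hence \eqref{kin} has a unique solution for all times, obtained step by step, and the $\rho_j(\tau)$ are symmetric.

Let $\omega_{j,\tau,y}$ be the translation invariant quasi-free state on $\Z$ in which the wave $e^{\ii kx}$ has occupation $r_j(\tau,y,\varepsilon(k))$ for $k>0$ and $l_j(\tau,y,\varepsilon(k))$ for $k<0$.

\begin{proposition}\label{kinetic}
Let $|\lambda|<\lambda_0$. For all $N$, $j$, $\tau\ge0$ and all local observables $A$,
\[
\lim_{L\to\infty}\int_0^1\Bigl|\omega\bigl(\alpha_{\tau L}(A_{j,\lfloor Ly\rfloor})\bigr)-\omega_{j,\tau,y}(A)\Bigr|\,dy=0 .
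\]
\end{proposition}

In Sections 3 to 5, $N$ is fixed, and the letter $s$ denotes a microscopic time shift.

\section{Expansion of the dynamics over one step}

\subsection{The Dyson series}

We call the $2N$ end sites of the reservoirs {\it ports}. For a port $i$, let $f^i$ be its basis vector, $f^i_t=e^{\ii th}f^i$ and $G^{ii'}(t)=\la f^i,f^{i'}_t\ra$. This function vanishes unless $i$ and $i'$ belong to the same reservoir. On a half-line the corresponding function is $G(t)=\int\nu e^{\ii tE}dE=O(|t|^{-3/2})$. Expanding $e^{\ii th}$ in powers of $h$ shows that, for $|t|\le L/8$,
\begin{equation}\label{G}
G^{ii'}(t)=\delta_{ii'}G(t)+O(e^{-cL}),\qquad|G^{ii'}(t)|\le g(t):=C(1+|t|)^{-3/2}.
\end{equation}

A {\it step} is an interval $I=[t_0,t_1]$ of length at most $L/8$, with $t_0/L$ and $t_1/L$ fixed. The dynamics in the interaction picture is $\cU_{t,t'}=\alpha^0_t\alpha_{t'-t}\alpha^0_{-t'}$, and we write $\cU=\cU_{t_0,t_1}$. Duhamel's formula gives
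\begin{equation}\label{duh}
\cU(a(u))=a(u)+\sum_i\int_I\la u,f^i_t\ra B^i(t)\,dt,\qquad B^i(t)=\ii\lambda\,\cU_{t_0,t}\alpha^0_t\bigl([W,a(f^i)]\bigr).
\end{equation}

\begin{lemma}\label{dyson}
If $|\lambda|$ is smaller than a universal constant, there are finite measures $\mu^i$ on a set of labels $\gamma$, independent of $L$ and $I$, such that
\begin{equation}\label{B}
B^i(t)=\int\mu^i(d\gamma)\,c^L_\gamma\,{\bf 1}(t-d_\gamma\ge t_0)\,R_\gamma(t),\qquad R_\gamma(t)=\prod_{l=1}^{p}a^\#\bigl(f^{i_l}_{t+s_l}\bigr).
\end{equation}
The odd number $p$, the ports $i_l$ and the shifts $s_l\in[-d_\gamma,0]$ depend only on $\gamma$. The numbers $c^L_\gamma$ have modulus at most $1$ and converge as $L\to\infty$. Their limit is zero unless all $i_l$ belong to the same contact as $i$. The labels of order $\lambda^{m+1}$ have $p=2m+3$ and total mass at most $(C|\lambda|)^{m+1}$. The operators $\cU^{-1}(a(u))$ and $\cU^{-1}(B^i(t))$ have expansions of the same kind, with positive shifts.
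\end{lemma}

\begin{proof}
This is the argument of [FMU, Theorem 4.1]. Write $W$ as a sum of quartic monomials, using $n-\frac12=\frac12[a^*,a]$, and expand $\cU_{t_0,t}$ in its Dyson series. The graded commutator of two monomials is a signed sum, over pairs consisting of one field from each, of the anticommutator of the pair times the product of the other fields. Thus each new vertex $W$ contracts one of its fields with a field left over from the previous vertices, and adds three fields.

A term with $m$ new vertices is therefore described by a tree and $m$ times, which make up the label. It is a monomial of degree $2m+3$ multiplied by $m$ functions $G^{ii'}$. We define $\mu^i$ by replacing these functions by $g$, and $c_\gamma^L$ as the ratio. A field is contracted at most once, so there are at most $C^m$ trees if the time order of the vertices is disregarded. For each tree, the sum over the orders is at most the unrestricted time integral $\|g\|_1^m$. The statements on $c^L_\gamma$ follow from \eqref{G}. For the inverse, reverse time and note that $\cU^{-1}\cU_{t_0,t}=\cU_{t_1,t}$.
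\end{proof}

In particular, $p$ has moments of all orders under $\mu^i$, each of size $O(\lambda)$. For two half-lines, the same expansion converges for arbitrarily long intervals. It shows that $S$ and $S^{-1}$ exist, and that
\begin{equation}\label{S}
S(a(u))=a(u)+\sum_\pm\int_\R\la u,f^\pm_t\ra\,\alpha^0_t(B^\pm)\,dt
\end{equation}
for a dense set of $u$. Here $B^\pm$ is given by \eqref{B} with $t=0$, $t_0=-\infty$ and the limiting coefficients.

\subsection{A bound on diagrams}

Fix a step $I$, a constant $b$ and a finite set ${\mathbb I}$ of integers. A family $(w_n)_{n\in{\mathbb I}}$ in $\fh$ is {\it admissible} if $\sum_n|\la w_n,u\ra|^2\le b^2\|u\|^2$ for all $u$. For suitable $b$, orthonormal families are admissible. By \eqref{G} and Schur's test, so are the families $f^i_{n+s}$ with $n+s$ confined to any one step, and their images under contractions.

A {\it diagram} is a finite connected graph, possibly with loops and multiple edges, with the following data.
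\begin{itemize}
\item[-] Each vertex $v$ has an index $n_v\in{\mathbb I}$. Each edge from $v$ to $w$ carries a matrix $K(n_v,n_w)$ of norm at most $b^2$.
\item[-] A vertex may carry {\it terminals}, which are half-edges with an external index equal to $n_v$.
\item[-] A vertex may carry {\it factors}. A factor is either a single field $a^\#(w_{n_v})$ with an admissible family $w$, or a {\it cluster} $c(n_v)\prod_la^\#(f^{i_l}_{n_v+s_l})$, where $|c|\le1$ and $c(n)=0$ unless all $n+s_l\in I$. A cluster without fields is a scalar weight.
\end{itemize}
At every vertex, the total number of edge ends, terminals and fields must be even. The value of the diagram is the product of all matrix elements and of all factors, taken in a prescribed order, summed over the $n_v$ with the external indices held fixed. It is an operator on the Fock space ${\mathcal F}$.

\begin{lemma}\label{diag}
Let $p-1$ be the total number of fields in a diagram ${\mathcal D}$. The following hold with constants $C,K$ that depend only on $b$, on the graph with its terminals, and on the number of factors.
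\begin{itemize}
\item[(i)] If there is one terminal, then $\|\sum_mu_m{\mathcal D}(m)\|\le Cp^K\|u\|_{\ell^2}$.
\item[(ii)] If the terminals are divided into $q\ge1$ incoming and $q'\ge1$ outgoing ones, then ${\mathcal D}$ has norm at most $Cp^K$ as a map from $\ell^2({\mathbb I}^q)\otimes{\mathcal F}$ to $\ell^2({\mathbb I}^{q'})\otimes{\mathcal F}$.
\item[(iii)] If there is no terminal, and the weight of some vertex vanishes outside a set of ${\sf n}$ indices, then $\|{\mathcal D}\|\le Cp^K{\sf n}$.
\end{itemize}
\end{lemma}

\begin{proof}
For (iii), attach two terminals to the vertex in question and use (ii). For a diagram with terminals, let $\pi$ be the largest cardinality of a set of vertices which is left by exactly one edge or terminal, or $\pi=0$ if there is no such set. Note that every non-empty set is left by at least one. The {\it size} is the number of vertices plus the number of factors. We prove (i) and (ii) together, by induction on the pair $(\pi,\text{size})$ in lexicographic order.

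{\it Exchange of factors.} Expand the graded commutator of two factors at different vertices $v,w$ into anticommutators of fields. If one factor is a single field, the anticommutator is a matrix in $(n_v,n_w)$ of norm at most $b^2$, which we regard as a new edge. If both are clusters, it is a function of $d=n_w-n_v$ which is summable, by \eqref{G}. For fixed $d$ we then merge the two vertices and the two clusters, and absorb the shift by $d$ into the edges, terminals and factors at $w$.

In both cases we get a combination of diagrams of smaller size, with coefficients of total modulus at most $Cp^2$. The parity condition is preserved. Neither adding an edge nor merging vertices increases $\pi$. By the induction hypothesis we may therefore reorder factors at different vertices at will.

{\it One terminal.} Here $\pi$ is the number of vertices. By parity, $Y=\sum u_m{\mathcal D}(m)$ is odd, and $\|Y\|^2\le\|\{Y,Y^*\}\|$. Each term of the anticommutator contains the graded commutator of a factor of $Y$ with a factor of $Y^*$. It is thus a diagram with two terminals, made of two copies of ${\mathcal D}$ joined by an edge or at a vertex. A set of its vertices with exactly one exit is a proper subset of one copy. So $\pi$ has decreased, and (ii) gives (i).

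{\it Several terminals.} Remove a vertex $v$ that carries an incoming terminal. The remainder splits into components, whose edges to $v$ we regard as terminals. These are diagrams of smaller size and no larger $\pi$. Call a component active if it carries an outgoing terminal of ${\mathcal D}$, and passive otherwise. Reorder the factors so that the passive components act first, then $v$, then the active components. Then ${\mathcal D}$ is the composition of the following maps.

First, project onto the subspace where all incoming indices at $v$ have a common value $n$. For each $n$, apply the passive components, with their edges to $v$ tested against the $n$-th rows or columns of the corresponding matrices. These vectors have norm at most $b^2$, so this map is bounded, by (i) or (ii). Next, multiply by the factors and loops at $v$. Then copy $n$ to the outgoing terminals at $v$ and to the edges leading to active components. There is at least one of these, so copying is an isometry. Finally, apply the matrices on these edges and then the active components, which are bounded by (ii).
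\end{proof}

We shall apply the lemma to time integrals. These reduce to sums if we write each time as $n+s$ with $s\in[0,1)$ and integrate over the $s$ last.

\section{Derivation of the kinetic equation}

\subsection{Symbols}

In one reservoir, $h$ has the eigenvectors $e_n(x)=\sqrt{2/L}\,\sin(\pi nx/L)$, $0<n<L$. Define $\hat ke_n=(\pi n/L)e_n$ and $Ze_n=e_{n+1}$, with $e_L=0$. An {\it elementary symbol} is a finite sum $F(z,k)=\sum_me^{-\ii\pi mz}g_m(k)$ with $g_m\in C_c^\infty(0,\pi)$ and $z\in\R/2\Z$. We put $\Op F=\sum_mZ^mg_m(\hat k)$. A symbol for the ring is an $N$-tuple $(F_j)$, and the phase space of each reservoir carries the measure $dz\,dk/2\pi$.

For a norm-bounded sequence of operators $P$ on $\fh$, indexed by $L$, we write $P\sim F$ if
\[
L^{-1}\|P-\Op F'\|_\HS^2\to\|F-F'\|^2_{L^2}\qquad\text{for all elementary }F'.
\]
These are locally Toeplitz sequences in the sense of [Ti]. The relation is compatible with sums, products and adjoints, as one checks for elementary symbols and extends by approximation. Consequently, $L^{-1}\tr\varphi(P)\to\int\varphi(F)$ for selfadjoint $P$ and continuous $\varphi$.

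Put $\theta_i=0$ if the port $i$ is a left end and $\theta_i=1$ if it is a right end. If $i$ belongs to reservoir $j$, let
\[
F^i(\tau,E)=F_j(\tau v+\theta_i,k).
\]
The map $(\tau,E)\mapsto(z,k)$ in this formula preserves Lebesgue measure. When $\tau L$ runs through a step, it is injective, and we call its image the region {\it swept} by $i$. The regions swept by different ports are disjoint.

Poisson summation over $n$ gives the following representation. Let $P$ be elementary, let $t=\tau L$ and $t'=\tau'L$ with $\tau,\tau'$ bounded, and let $x=Ly+O(1)$ and $x'=Ly'+O(1)$. For ports we take $y$ equal to $\theta_i$. Then
\begin{equation}\label{line}
\la e^{\ii th}\delta_{j,x},Pe^{\ii t'h}\delta_{j,x'}\ra=\sum_{\ell\in2\Z\pm y\pm y'}\int g_\ell(\tau,E)\,e^{-\ii(t-t')E+\ii L\ell\arcsin(E/2)}\,dE .
\end{equation}
The amplitudes $g_\ell$ are supported in a fixed compact subset of $(-2,2)$. They are bounded with all their derivatives, uniformly in $L$, $\ell$, $y$ and $y'$. Indeed, for $P=Z^mg(\hat k)$ the left side is
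\[
\frac2\pi\sum_{m'\in\Z}\int g(k)\sin\bigl((k+\tfrac{\pi m}L)x\bigr)\sin(kx')\,e^{-\ii t\varepsilon(k+\pi m/L)+\ii t'\varepsilon(k)+2\ii Lm'k}\,dk,
\]
and $k=\frac\pi2+\arcsin(E/2)$. The complex conjugate of \eqref{line} has the same form, by the substitution $E\to-E$.

The number $\ell$ is the distance travelled, in units of $L$. The phase is stationary only if $\ell=(\tau-\tau')v$, and integration by parts has three consequences, up to errors $O(L^{-\infty})$:
\begin{itemize}
\item[(P1)] only boundedly many $\ell$ contribute;
\item[(P2)] between ports, at times in the same step, only $\ell=0$ contributes;
\item[(P3)] if $\tau-\tau'\ge c>0$, only $\ell\ge c'>0$ contribute.
\end{itemize}

\begin{lemma}\label{symb}
Let $P\sim F$, let $I$ be a step, and write $t=\tau L$.
\begin{itemize}
\item[(a)] For fixed $s,s'$, we have in $L^2(I/L,d\tau)$
\[
\la f^i_{t+s},Pf^{i'}_{t+s'}\ra\to\delta_{ii'}\int\nu(E)e^{\ii(s'-s)E}F^i(\tau,E)\,dE .
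\]
If $P$ is elementary, then $|\la f^i_t,Pf^{i'}_{t'}\ra|\le C(1+|t-t'|)^{-2}$ for $t,t'\in I$.
\item[(b)] For fixed $\tau,d,d'$ and $w_x=e^{\ii th}\delta_{j,x}$, $x=\lfloor Ly\rfloor$, we have in $L^2(dy)$
\[
\la w_{x+d'},Pw_{x+d'+d}\ra\to\int_0^\pi\bigl[F_j(\tau v-y,k)e^{-\ii kd}+F_j(\tau v+y,k)e^{\ii kd}\bigr]\frac{dk}{2\pi}.
\]
\item[(c)] Let $b_L$ be uniformly bounded, with $b_L(\tau L)\to b(\tau)$ in $L^2$. Then $\int_Ib_L(t)|f^i_t\ra\la f^i_t|\,dt$ has the symbol which equals $2\pi\nu(E)b(\tau)$ on the region swept by $i$, and zero elsewhere.
\end{itemize}
\end{lemma}

\begin{proof}
For elementary $P$, (a) and (b) are read off from the terms with $\ell=0$. By admissibility, the $L^2$ norms of the left sides are at most $CL^{-1/2}\|P\|_\HS$. Those of the right sides are at most $C\|F\|_{L^2}$. This gives the general case.

Call the operator in (c) $P'$ and the asserted symbol $F''$. By (a), $L^{-1}\tr(P'^*\Op F')\to\la F'',F'\ra$ for elementary $F'$. By \eqref{G} and Plancherel's theorem, $L^{-1}\|P'\|_\HS^2\to\int|b|^2\int|G|^2=\|F''\|^2$.
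\end{proof}

We encode the solution of \eqref{kin} at time $\tau$ in the symbol $F_\tau$ given by
\[
F_{\tau,j}(\tau v-y,k)=r_j(\tau,y,E),\qquad F_{\tau,j}(\tau v+y,k)=l_j(\tau,y,E).
\]
Then \eqref{kin} says that the symbol changes during a step only on the swept regions. There, for the two ports $i^-,i^+$ of each contact and for each $\tau$,
\begin{equation}\label{rule}
\bigl(F^{i^-}(\tau,\cdot),F^{i^+}(\tau,\cdot)\bigr)\quad\text{is replaced by its image under }\cS .
\end{equation}

\subsection{The two-point function}

From now on $0\le Q\le1$, $Q$ leaves each reservoir invariant, and $Q\sim F$. We denote by $Q'$ the operator that gives the two-point function of $\omega_Q\circ\cU$.

\begin{lemma}\label{two}
$Q'$ has the symbol obtained from $F$ by the rule \eqref{rule}.
\end{lemma}

\begin{proof}
Insert \eqref{duh} and \eqref{B} into $\omega_Q(\cU(a^*(u))\,\cU(a(w)))$. By Lemma \ref{diag}(i), the contribution to $Q'$ of given labels is bounded in norm by a polynomial in their degrees. By dominated convergence we may treat the labels separately, and discard those with $c^L_\gamma\to0$.

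Apply Wick's theorem. A term with one cluster is of the form
\begin{equation}\label{form}
\Bigl(\int_Ib_L(t)\,|f^i_t\ra\la f^{i'}_t|\,dt\Bigr)e^{-\ii sh}
\end{equation}
multiplied by $Q$, or the adjoint of such an operator. Here $b_L$ contains the pair functions inside the cluster, and $i'=i$ by gauge invariance.

A term with two clusters is of the form $\iint{\sf k}(t,t')|f^i_t\ra\la f^{i'}_{t'}|\,dt\,dt'$. Since the clusters are odd, ${\sf k}$ contains at least one pair function that connects them. In these pair functions, replace $Q$ and $1-Q$, one after the other, by elementary approximations. The error in $L^{-1/2}\|\cdot\|_\HS$ can be made arbitrarily small. After the replacement $|{\sf k}|\le C(1+|t-t'|)^{-2}$, so the term is an absolutely convergent integral over $s=t'-t$ of operators \eqref{form}. If $i\ne i'$, then $b_L\to0$, by gauge invariance or by Lemma \ref{symb}(a), and the term has symbol zero.

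Lemma \ref{symb}(a) and (c) now give the symbol of every term. It vanishes outside the swept regions. On a half-line, $\int_\R|f_t\ra\la f_t|\,dt=2\pi\nu$. Hence the value at the point $(\tau,E)$ swept by $i^\pm$ equals the corresponding Wick term for \eqref{S} in the state $\omega_\rho$, where $\rho=(F^{i^-}(\tau,\cdot),F^{i^+}(\tau,\cdot))$. These terms add up to $\cS[\rho]$.
\end{proof}

\subsection{Higher correlations}

Fix a final time $T=\tau L$ and divide $[0,T]$ into steps $I_0,\dots,I_{n-1}$, with evolutions $\cU_0,\dots,\cU_{n-1}$. A {\it tree observable} is built as follows. Its {\it root} is
\begin{equation}\label{root}
\sum_xc_x\,\alpha^0_T(A_{j,x}),
\end{equation}
where $A$ is an even monomial, and the weights $|c_x|\le1$ may depend on $L$ in any way. Then, finitely many times, a field $a(w)$ is replaced by a new vertex
\begin{equation}\label{graft}
\int\chi(t/L)\,\la w,f^i_t\ra\,R_\gamma(t)\,dt,
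\end{equation}
or a field $a^*(w)$ by the adjoint of this expression. The function $\chi$ is smooth, and $\chi(t/L)$ is supported in the interior of a step earlier than that of the vertex to which the field belongs. The root counts as later than all steps. The data $\chi,i,\gamma$ do not depend on $L$.

The fields that remain are the {\it legs}. Let $\cX_q$ be the set of tree observables whose vertices, apart from the root, lie in the steps $I_q,\dots,I_{n-1}$.

Let $X\in\cX_{q+1}$. By \eqref{duh} and \eqref{B}, $\cU_q(X)$ is an integral, with respect to a finite measure, of operators $X_{\boldsymbol\gamma}$. In $X_{\boldsymbol\gamma}$ some legs of $X$ are replaced by vertices in the step $I_q$, with labels $\boldsymbol\gamma$. Regard the legs of $X$ as single fields and the new vertices as clusters. Lemma \ref{diag}(iii) then gives
\begin{equation}\label{dom}
\|X_{\boldsymbol\gamma}\|\le C_X\,L\,p(\boldsymbol\gamma)^{K_X},
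\end{equation}
which is integrable. The new vertices have sharp time cutoffs. For fixed $\boldsymbol\gamma$, replacing these by smooth ones as in \eqref{graft} changes $X_{\boldsymbol\gamma}$ by an arbitrarily small multiple of $L$, again by Lemma \ref{diag}(iii). Up to this error and a bounded scalar factor, $X_{\boldsymbol\gamma}$ belongs to $\cX_q$.

\begin{lemma}\label{chaos}
For $X\in\cX_{q+1}$ and $\cU=\cU_q$, we have $\omega_Q(\cU(X))-\omega_{Q'}(X)=o(L)$.
\end{lemma}

\begin{proof}
Expand $\omega_Q(X_{\boldsymbol\gamma})$ by Wick's theorem. Each leg of $X$ has either been kept or been replaced by a cluster. A pairing connects the legs into {\it blocks}, each containing an even number of legs.

The pairings whose blocks all have two legs add up to Wick's formula for $X$, with the two-point functions of the substituted legs in place of the pair functions. By Lemma \ref{diag}(i) and (iii), this sum obeys a bound of the form \eqref{dom}. Its integral over $\boldsymbol\gamma$ is $\omega_{Q'}(X)$. By dominated convergence, it remains to show that a fixed pairing with a block of at least four legs contributes $o(L)$. We may assume that the cutoffs are smooth.

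{\it Reduction to an oscillatory integral.} The contribution is a connected diagram without fields. Its edges are matrix elements of $1$, $Q$ or $1-Q$. All its degrees are even, so it stays connected when an edge is cut. By Lemma \ref{diag}(ii), changing the operator on an edge by $P$ changes the value by at most $C\|P\|_1\le C'L^{1/2}\|P\|_\HS$. We may therefore replace the operators, one after the other, by elementary ones.

Fix the position $x$ of the root, orient the edges, and insert \eqref{line}. By (P1) it suffices to consider one value $\ell_e$ for each edge $e$. The shifts $s_l$ are absorbed into the amplitudes. We obtain
\[
\int\prod_edE_e\prod_{v\ne\rm root}dt_v\;\cA(t/L,E)\;e^{-\ii\sum_vt_v(\operatorname{div}E)_v+\ii L\phi(E)},
\]
where $\operatorname{div}E$ is the net inflow at a vertex, $t_{\rm root}=T$, and
\[
\phi(E)=\sum_e\ell_e\arcsin(E_e/2).
\]
The amplitude $\cA$ has compact support and is bounded with all its derivatives, uniformly in $L$ and $x$.

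Integrate over the $t_v$ and write $E=E^0+\xi^\sharp/L$. Here $E^0$ is a flow with zero divergence, and $\xi^\sharp$ is the flow on a fixed spanning tree whose divergence at the vertices other than the root is $\xi$. The powers of $L$ cancel. Up to a constant, the modulus of the result is at most
\begin{equation}\label{osc}
\int d\xi\,\Bigl|\int dE^0\;\hat\cA(\xi,E^0+\xi^\sharp/L)\,e^{\ii L\phi(E^0+\xi^\sharp/L)}\Bigr|,
\end{equation}
where $\hat\cA$ and its derivatives decrease rapidly in $\xi$.

{\it The phase is not stationary.} The clusters of the large block are connected to one another by edges within $I_q$. These have $\ell_e=0$, by (P2). Each leg in the block gives an edge from one of these clusters to a vertex of the tree $X$. Choose three such edges, with end points $v_1,v_2,v_3$, not necessarily distinct.

Among the last common ancestors of two of the $v_l$, let $c$ be the one farthest from the root, say that of $v_1$ and $v_2$. We obtain three paths $\Pi_1,\Pi_2,\Pi_3$ from the block to $c$ which have no edge in common. The path $\Pi_1$ runs forward in time. If we orient its edges in this direction, they all have $\ell_e\ge c'>0$, by (P3).

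Let ${\sf a}$ be the unit flow that goes out along $\Pi_1$, returns along $\Pi_2$ and closes inside the block. Define ${\sf b}$ in the same way with $\Pi_3$ in place of $\Pi_2$. Outside the block, only the edges of $\Pi_1$ carry both flows. Therefore
\[
\partial_{\sf a}^2\partial_{\sf b}\,\phi=\sum_{e\in\Pi_1}\ell_e\,\Bigl(\frac1v\Bigr)''(E_e)\ge\frac{c'}8 .
\]
Van der Corput's lemma in several variables [St, Ch.~VIII, Prop.~5] states that if a third derivative of $\phi$ is bounded away from zero on the support of the amplitude, then the integral is $O(L^{-1/3})$. The constant is controlled by the size of the support, the $C^1$ norm of the amplitude and the $C^4$ norm of $\phi$. So \eqref{osc} is $O(L^{-1/3})$ uniformly in $x$, and the sum over $x$ is $o(L)$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{kinetic}]
Let $\psi_0=\omega=\omega_{Q_0}$ and $\psi_{q+1}=\psi_q\circ\cU_q$, so that $\omega\circ\alpha_T=\psi_n\circ\alpha^0_T$. Let $Q_{q+1}$ give the two-point function of $\omega_{Q_q}\circ\cU_q$. By Lemma \ref{two}, every $Q_q$ has a symbol, and $Q_n\sim F_\tau$.

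We claim that $\psi_q(X)-\omega_{Q_q}(X)=o(L)$ for all $X\in\cX_q$. This is trivial for $q=0$. If it holds for $q$, and $X\in\cX_{q+1}$, then
\[
\psi_{q+1}(X)=\psi_q(\cU_q(X))=\omega_{Q_q}(\cU_q(X))+o(L)=\omega_{Q_{q+1}}(X)+o(L).
\]
The second equality follows from \eqref{dom} by dominated convergence, and the third is Lemma \ref{chaos}.

Apply the claim with $q=n$ to \eqref{root}. Since the weights $c_x$ are arbitrary,
\[
\sum_x\bigl|\omega(\alpha_T(A_{j,x}))-\omega_{Q_n}(\alpha^0_T(A_{j,x}))\bigr|=o(L).
\]
Wick's theorem and Lemma \ref{symb}(b) complete the proof.
\end{proof}

\section{Entropy production and conductivity of a contact}

In this section $0<|\lambda|<\lambda_0$, and constants may depend on $\lambda$. We write $\brho=1-\rho$, $\|u\|_1=\int|u|\,dE$ and $\|u\|_\nu=\int\nu|u|\,dE$, with a sum over $\pm$ in the case of pairs. The pair $(M_\beta,M_\beta)$ is also denoted by $M_\beta$, and we allow $\beta=\pm\infty$. With $\eta(x)=-x\ln x-(1-x)\ln(1-x)$, the {\it entropy production} and the {\it energy current} of a contact are
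\[
D(\rho)=\sum_\pm\int\bigl[\eta(\trho^\pm)-\eta(\rho^\pm)\bigr]dE,\qquad\cP(\rho)=\frac1{2\pi}\int E\,(\trho^+-\rho^+)\,dE .
\]

\subsection{A quantitative $H$-theorem}

Let $d\sigma=\delta(E_1+E_2-E_3-E_4)\prod_{l=1}^4\nu(E_l)\,dE_l$. The violation of detailed balance is measured by
\begin{gather*}
\Delta_\rho=\rho^-(E_1)\rho^+(E_2)\brho^-(E_3)\brho^+(E_4)-\brho^-(E_1)\brho^+(E_2)\rho^-(E_3)\rho^+(E_4),\\
\|\Delta\|_\square=\sup_{|m_l|\le1}\Bigl|\int\Delta\prod_{l=1}^4m_l(E_l)\,d\sigma\Bigr| .
\end{gather*}

\begin{proposition}\label{H}
For every $\rho$ we have $\sum_\pm\int E(\trho^\pm-\rho^\pm)\,dE=0$, $D(\rho)\ge0$ and
\[
\|\trho-\rho\|_1+\|\Delta_\rho\|_\square\le C\sqrt{D(\rho)} .
\]
\end{proposition}

\begin{proof}
{\it Step 1: a finite system.} Take $N=2$ and $I=[0,L/8]$. Let $Q$ be a function of $h$ in each reservoir, with symbols $\rho^-$ and $\rho^+$; averages of $\rho^\pm$ over the cells $[\pi n/L,\pi(n+1)/L]$ will do. Let $\psi=\omega_Q\circ\cU$. Since $\cU(H^0)-H^0$ is bounded uniformly in $L$, Lemma \ref{two} gives the conservation of energy. The state $\psi$ has the same entropy as $\omega_Q$ and the same two-point function as $\omega_{Q'}$. Hence their relative entropy is
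\begin{equation}\label{ent}
0\le{\rm Ent}(\psi|\omega_{Q'})=\tr\eta(Q')-\tr\eta(Q)=\frac L{8\pi}D(\rho)+o(L).
\end{equation}

{\it Step 2: Marton's inequality} (cf.\ [DMTL]). For an even operator $Y$, let ${\rm Lip}(Y)=\sup_{\|u\|=1}\|[a^\#(u),Y]\|$. We claim that
\begin{equation}\label{marton}
|\psi(Y)-\omega_{Q'}(Y)|\le4\,{\rm Lip}(Y)\sqrt{2\dim\fh\;{\rm Ent}(\psi|\omega_{Q'})} .
\end{equation}
In an eigenbasis of $Q'$, after a Jordan--Wigner transformation, $\omega_{Q'}=\bigotimes_n\omega_n$. Let $\psi_{\le n}$ be the restriction of $\psi$ to the first $n$ modes, and $\Theta_n=\psi_{\le n}-\psi_{\le n-1}\otimes\omega_n$. Let $Y_n$ be the partial expectation of $Y$ in the modes after $n$. The difference in \eqref{marton} equals $\sum_n\Theta_n(Y_n)$.

Averaging $Y_n$ over conjugations by the two Majorana fields of mode $n$ changes it by at most $4\,{\rm Lip}(Y)$. The result depends only on the first $n-1$ modes, so $\Theta_n$ vanishes on it. Finally, $\sum_n\|\Theta_n\|^2\le2\,{\rm Ent}(\psi|\omega_{Q'})$, by Pinsker's inequality and the chain rule for relative entropy. The Cauchy--Schwarz inequality gives \eqref{marton}.

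{\it Step 3: an approximate KMS condition.} Let $x(m)=a^\#(mf^\pm)$ be a field on one of the half-lines, where $m$ is a function of $E$. Put $({\sf p},{\sf q})=(\rho^\pm,\brho^\pm)$ if $x$ is an annihilation operator, and $({\sf p},{\sf q})=(\brho^\pm,\rho^\pm)$ otherwise. By Wick's theorem, for all odd $X$,
\begin{equation}\label{kms}
\omega_\rho\bigl(x({\sf p}m)X\bigr)=\omega_\rho\bigl(X\,x({\sf q}m)\bigr).
\end{equation}
Let $x^{\rm out}=S(x)$, and define $\tilde{\sf p},\tilde{\sf q}$ with $\trho$ in place of $\rho$. Let $X$ be $B^\pm$ or a product of three fields $x_l(m_l)$. We claim that, if all multipliers have modulus at most $1$,
\begin{equation}\label{kmsout}
\bigl|\omega_\rho\bigl(x^{\rm out}(\tilde{\sf p}m)X\bigr)-\omega_\rho\bigl(X\,x^{\rm out}(\tilde{\sf q}m)\bigr)\bigr|\le C\sqrt{D(\rho)} .
\end{equation}
In the state $\tilde\omega=\omega_{\trho}\circ S^{-1}$ the left side vanishes, by \eqref{kms}. So it suffices to bound $\omega_\rho-\tilde\omega$ on $x^{\rm out}(m)X$ and on $Xx^{\rm out}(m)$. By density we may take all multipliers in $C_c^\infty(-2,2)$. In the system of Step 1, consider
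\[
Y=\int\chi(t/L)\;a^\#\bigl(m(h)f^i_t\bigr)\;\cU^{-1}(X(t))\,dt .
\]
Here $\chi$ is a fixed smooth bump inside the step, and $X(t)$ is $B^i(t)$ or the product of the fields $a^\#(m_l(h)f^{i_l}_t)$, all at the first contact. By Lemma \ref{dyson}, $Y$ is an integral of diagrams without terminals. A commutator with $a^\#(u)$ turns one field into a terminal. Thus ${\rm Lip}(Y)\le C$ by Lemma \ref{diag}(i), and $C$ does not depend on the multipliers.

By Lemmas \ref{dyson} and \ref{symb}(a), the operators $\cU^{\pm1}(a^\#(m(h)f_t^i))$ are integrals of monomials with fixed shifts from $t$, converging in norm uniformly in $L$. The same is true of $B^i(t)$ and $\cU^{-1}(B^i(t))$. Lemmas \ref{symb}(a) and \ref{two} therefore give
\[
L^{-1}\psi(Y)\to\omega_\rho\bigl(x^{\rm out}(m)X\bigr)\int\chi,\qquad L^{-1}\omega_{Q'}(Y)\to\tilde\omega\bigl(x^{\rm out}(m)X\bigr)\int\chi .
\]
The opposite order is treated in the same way. Now \eqref{ent} and \eqref{marton} imply \eqref{kmsout}.

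{\it Step 4: the bound on $\trho-\rho$.} Fix one side and write \eqref{S} as $a^{\rm out}(u)=a(u)+B(u)$. By time invariance, each of the forms
\begin{gather*}
\omega_\rho\bigl(a^{\rm out}(u)^*B(w)\bigr),\qquad\omega_\rho\bigl(\{a^{\rm out}(u)^*,B(w)\}\bigr),\\
\omega_\rho\bigl(B(u)^*a(w)\bigr),\qquad\omega_\rho\bigl(\{B(u)^*,a(w)\}\bigr)
\end{gather*}
equals $\int\bar w\,u\,z\,dE$ for some function $z$. Call these functions $z_1,\dots,z_4$, in the order listed. Then $\trho-\rho=z_1+z_3$. The anticommutation relations give $z_2+z_4=0$. By \eqref{kms}, $z_3=\rho z_4$, and by Lemma \ref{dyson}, $|z_4|\le1/2$ for small $\lambda$.

Carrying out the time integral in \eqref{S}, we find $\int mz_1\,dE=2\pi\,\omega_\rho(a^{\rm out}(mf)^*B)$, and similarly for $z_2$. Thus \eqref{kmsout} with $X=B$ says that $\|z_1-\trho z_2\|_1\le C\sqrt D$. Since $(1+z_4)(\trho-\rho)=z_1-\trho z_2$, the bound follows.

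{\it Step 5: the bound on $\Delta_\rho$.} Take
\[
x_1=a^{\rm out}(m_1f^-),\quad x_2=a(m_2f^+),\quad x_3=a^*(m_3f^-),\quad x_4=a^*(m_4f^+).
\]
By \eqref{S} and Lemma \ref{dyson},
\[
\omega_\rho\bigl(\{x_4,[x_3,\{x_2,x_1\}]\}\bigr)=2\pi\int\bar m_1\bar m_2m_3m_4\;{\sf t}\;d\sigma .
\]
Here ${\sf t}$ is $\pm\ii\lambda$ plus the Fourier transform, in $(E_2,E_3,E_4)$, of a measure of mass $O(\lambda^2)$, uniformly in $\rho$.

The left side is a sum of expectations of products of the four fields. In each product, multiply every $m_l$ by its factor ${\sf p}$, or by $\tilde{\sf p}$ for $l=1$. Move the fields one by one from the left to the right end, using \eqref{kms} and \eqref{kmsout}. This restores the order, with the factors ${\sf q}$ and $\tilde{\sf q}$ in place of ${\sf p}$ and $\tilde{\sf p}$. Hence $\|{\sf t}\tilde\Delta\|_\square\le C\sqrt D$, where $\tilde\Delta$ is $\Delta_\rho$ with $\trho^-(E_1)$ in place of $\rho^-(E_1)$.

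Multiplication by exponentials preserves $\|\cdot\|_\square$. Therefore
\[
\bigl(|\lambda|-O(\lambda^2)\bigr)\|\tilde\Delta\|_\square\le C\sqrt D ,
\]
and Step 4 allows us to replace $\tilde\Delta$ by $\Delta_\rho$.
\end{proof}

For finite $\beta$, let ${\mathcal H}(\rho|M_\beta)$ be the integral over $E$, summed over $\pm$, of
\begin{equation}\label{relent}
-\eta(\rho)+\beta E\rho+\ln(1+e^{-\beta E})\ \ge\ 2(\rho-M_\beta)^2 .
\end{equation}
Conservation of energy gives $D(\rho)={\mathcal H}(\rho|M_\beta)-{\mathcal H}(\trho|M_\beta)$. In particular, $\cS[M_\beta]=M_\beta$. We also note that $|\cP(\rho)|\le C\sqrt{D(\rho)}$.

\subsection{Distributions with small entropy production}

\begin{lemma}\label{rigid}
If $\rho_n$ are symmetric and $D(\rho_n)\to0$, then a subsequence converges in $L^1$ to $M_\beta$ for some $\beta\in[-\infty,\infty]$.
\end{lemma}

\begin{proof}
Since $\Delta_\rho$ is a difference of two products, $\int\Delta_\rho^2\,d\sigma\le2\|\Delta_\rho\|_\square$. So $\Delta_{\rho_n}\to0$ in measure. Pass to a subsequence with a weak$^*$ limit $\rho$. We use the variables $E_1=E+u$, $E_3=E$, $E_2=E'$, $E_4=E'+u$.

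Suppose first that $\rho^+\brho^+$ does not vanish almost everywhere. Choose $0\le\varphi\in C_c^\infty(-2,2)$ with $\int\varphi\rho^+\brho^+>0$. For small $u$, integrating $\Delta_{\rho_n}$ against $\varphi(E')$ gives
\begin{equation}\label{sum}
A_n(u)\bigl[\rho_n^-(E+u)-\rho_n^-(E)\bigr]+A'_n(u)\,\rho_n^-(E+u)\brho_n^-(E)\to0
\end{equation}
in $L^2(dE\,du)$, where
\begin{align*}
A_n(u)&=\int\varphi(E')\,\brho_n^+(E')\rho_n^+(E'+u)\,dE',\\
A_n'(u)&=\int\bigl[\varphi(E')-\varphi(E'-u)\bigr]\rho_n^+(E')\,dE'=O(u).
\end{align*}
The functions $A_n$ are uniformly bounded. By weak convergence, $\lim_n\int_0^{u_0}A_n\ge cu_0$ for all small $u_0$. The set of $u\in(0,u_0)$ with $|e^{\ii u\xi}-1|<\epsilon\min(1,u_0|\xi|)$ has measure $O(\epsilon u_0)$. Hence, for large $n$ and all $\xi$,
\[
\int_0^{u_0}A_n(u)^2\,|e^{\ii u\xi}-1|^2\,du\ge c'u_0\min(1,u_0^2\xi^2).
\]
Let $g_n=\zeta\rho_n^-$ with $\zeta\in C_c^\infty(-2,2)$. From \eqref{sum} and Plancherel's theorem,
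\[
\limsup_n\int|\hat g_n(\xi)|^2\min(u_0^{-2},\xi^2)\,d\xi\le C,
\]
with $C$ independent of $u_0$. So $\rho_n^-$ converges strongly, and $\rho^-\in H^1_{\rm loc}$.

By symmetry $\rho^-(0)=1/2$, so the argument also applies with the two sides exchanged. Thus $\rho_n\to\rho$ in $L^1$, $\rho$ is continuous and $\Delta_\rho=0$. Divide the limit of \eqref{sum} by $u$ and let $u\to0$. This gives
\[
(\rho^-)'=-\beta\rho^-\brho^-,\qquad\beta=\int\varphi'\rho^+\Big/\int\varphi\rho^+\brho^+ .
\]
Hence $\rho^-=M_\beta$. In the same way $\rho^+=M_{\beta'}$, and the formula for $\beta$ gives $\beta=\beta'$.

The case where $\rho^-\brho^-$ does not vanish is identical. In the remaining case, $\rho^\pm$ take only the values $0$ and $1$. The convergence is then automatically strong, so $\Delta_\rho=0$. The two terms of $\Delta_\rho$ have disjoint supports, so both vanish. The first gives, for almost all $u>0$,
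\[
\int\rho^-(E+u)\brho^-(E)\,dE\cdot\int\rho^+(E')\brho^+(E'+u)\,dE'=0 .
\]
If the first factor vanishes for arbitrarily small $u$, then $\rho^-$ is non-increasing. Otherwise the second does, and $\rho^+$ is non-decreasing. The second term of $\Delta_\rho$ gives the same alternative with the sides exchanged. Neither function is constant, so both are monotone in the same direction. By symmetry, $\rho=M_{\pm\infty}$.
\end{proof}

For symmetric $\rho$, define $\beta(\rho)\in[-\infty,\infty]$ by
\[
\sum_\pm\int\nu E\,\bigl(\rho^\pm-M_{\beta(\rho)}\bigr)\,dE=0 .
\]
It depends continuously on $\rho$.

\begin{lemma}\label{coerc}
Let $\beta_*\in\R$. For all symmetric $\rho$ in a $\|\cdot\|_\nu$-neighbourhood of $M_{\beta_*}$, we have $\|\rho-M_{\beta(\rho)}\|_\nu\le C\sqrt{D(\rho)}$.
\end{lemma}

\begin{proof}
Write $M=M_{\beta(\rho)}$, $\rho=M+u$ and ${\sf k}=u/(M\bar M)$. The marginals of $\sigma$ in any two variables have densities at most $C\nu\otimes\nu$. Hence, in $L^1(\sigma)$,
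\[
\Delta_\rho={\sf w}\bigl[{\sf k}^-(E_1)+{\sf k}^+(E_2)-{\sf k}^-(E_3)-{\sf k}^+(E_4)\bigr]+O(\|u\|_\nu^2),
\]
where ${\sf w}=M(E_1)M(E_2)\bar M(E_3)\bar M(E_4)$.

If the lemma fails, there is a sequence $\rho\to M_{\beta_*}$ with $\|\Delta_\rho\|_\square=o(\|u\|_\nu)$. Integrate the linear term over all variables but $E_1$. The result is $\nu(E_1)$ times the sum of two terms. One is ${\sf k}^-(E_1)$ multiplied by a continuous, strictly positive function on $[-2,2]$. The other is an integral operator with continuous kernel, applied to $\nu{\sf k}$. The same holds for $E_2$ and ${\sf k}^+$.

By the Arzel\`a--Ascoli theorem, a subsequence of ${\sf k}/\|u\|_\nu$ converges in $\|\cdot\|_\nu$ to a continuous pair ${\sf k}_*\ne0$. For this pair the bracket vanishes identically, so ${\sf k}_*^\pm$ are affine with a common slope. They are odd, and the definition of $\beta(\rho)$ forces the slope to vanish. This is a contradiction.
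\end{proof}

\subsection{Linear response}

\begin{lemma}\label{lin}
There are linear maps ${\mathcal K}_\rho$ such that, whenever $\rho$ and $\rho+u$ take values in $[0,1]$,
\[
\|\cS[\rho+u]-\cS[\rho]-u-{\mathcal K}_\rho u\|_1\le C\|u\|_\nu^2 .
\]
The map ${\mathcal K}_\rho$ has norm $O(\lambda)$ from $L^1(\nu\,dE)$ to $L^1(dE)$, and also on $L^\infty$, uniformly in $\rho$. In the first of these norms it is Lipschitz continuous in $\rho\in L^1(\nu\,dE)$. Its transpose maps $C[-2,2]$ into $\nu\,C[-2,2]$.
\end{lemma}

\begin{proof}
On each side, \eqref{S} and Wick's theorem give
\[
\trho\,dE=\bigl(1+4\pi\nu\operatorname{Re}\cA_\rho\bigr)\rho\,dE+4\pi^2\nu\,d{\sf m}_\rho .
\]
Here $\omega_\rho(B^*\alpha^0_t(B))=\int e^{-\ii tE}d{\sf m}_\rho$. The function $\cA_\rho(E)$ is the integral over $\gamma$ of a sum of at most $p$ terms $\pm c_\gamma e^{-\ii s_lE}\omega_\rho(R)$, where $R$ is $R_\gamma(0)$ with one field removed.

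The derivative of the expectation of a monomial in the direction $u$ is a signed sum over pairs of its fields. Each term is a value of $\hat u(t)=\int\nu u\,e^{\ii tE}dE$ times the expectation of the other fields. So the first two derivatives of $\cA_\rho$ are bounded, uniformly in $E$, by $O(\lambda)\|u\|_\nu$ and $O(\lambda)\|u\|_\nu^2$.

For monomials $R,R'$ of norm at most $1$, the function $\omega_\rho(R\,\alpha_t^0(R'))$ is the Fourier transform of a measure of total variation at most $1$, by the spectral theorem. A removed pair multiplies this measure by a constant $\hat u(s)$ if both fields lie in the same cluster. Otherwise it convolves the measure with $\nu u\,e^{\ii sE}$ or with its reflection. So the first two derivatives of ${\sf m}_\rho$ obey the same bounds in total variation. This proves the expansion, the first norm bound and the Lipschitz continuity.

For continuous $\varphi$, each term of the transpose is $\nu$ times a continuous function, since the convolution of $\nu\varphi$ with a finite measure is continuous.

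For the bound on $L^\infty$, only the terms with a constant $\hat u(s)$ need comment. In these, $R$ and $R'$ are odd. Estimating the anticommutator with the adjoint gives $\|\int w(t)\alpha^0_t(R)\,dt\|\le Cp\|w\|_2$. So the measure has a density bounded by $Cpp'$.
\end{proof}

At $\rho=M_\beta$, the map ${\mathcal K}_\rho$ commutes with the exchange of the sides. We define $K_\beta$ by
\[
({\mathcal K}_{M_\beta}u)^+-({\mathcal K}_{M_\beta}u)^-=K_\beta(u^+-u^-).
\]
It preserves odd functions. For small $\lambda$, $2+K_\beta$ is invertible on $L^1$ and on $L^\infty$, so \eqref{kappa} is well defined. Let $\psi_\beta$ be the odd part of
\[
\frac1{4\pi}\,K_\beta^T\,(2+K_\beta^T)^{-1}E ,
\]
where $E$ is the identity function. By Lemma \ref{lin}, $\psi_\beta/\nu\in C[-2,2]$ depends continuously on $\beta$. Hence
\begin{equation}\label{kpsi}
\kappa(\beta)=2\int\psi_\beta\,\partial_\beta M_\beta\,dE
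\end{equation}
is continuous.

Let $\rho=M_\beta+u$ be symmetric, and put $g=u^+-u^-$. Up to errors $O(\|u\|_\nu^2)$, conservation of energy and Lemma \ref{lin} give $\cP=\frac1{4\pi}\int EK_\beta g$, and $\rho^++\trho^+-\rho^--\trho^-=(2+K_\beta)g$. Therefore
\begin{equation}\label{fd}
\cP(\rho)=\int\psi_\beta\,\bigl(\rho^++\trho^+-\rho^--\trho^-\bigr)\,dE+O(\|u\|_\nu^2).
\end{equation}

\begin{lemma}\label{pos}
$\kappa(\beta)>0$ for all $\beta\in\R$.
\end{lemma}

\begin{proof}
Write $M=M_\beta$. The function $g=(2+K_\beta)^{-1}\partial_\beta M$ is bounded and odd, and it is not zero. Let $\rho=M+\epsilon(-g,g)$. By Lemma \ref{coerc}, $D(\rho)\ge c\epsilon^2$ for small $\epsilon$. On the other hand, $D={\mathcal H}(\rho|M)-{\mathcal H}(\trho|M)$. Lemma \ref{lin} and Fatou's lemma give
\[
\limsup_{\epsilon\to0}\frac{D(\rho)}{\epsilon^2}\le\int\frac{g^2-(g+K_\beta g)^2}{M\bar M}\,dE=-\int K_\beta g\;\frac{\partial_\beta M}{M\bar M}\,dE=2\pi\kappa(\beta),
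\]
because $\partial_\beta M=-EM\bar M$.
\end{proof}

The integral in \eqref{fd} will turn out to be a gradient plus a time derivative. However, we have no bound on it in terms of $\sqrt D$ near zero temperature. We therefore replace it by a nonlinear expression, which keeps the gradient structure and does not see low temperatures.

A {\it probe} is a functional
\[
U(u)=\int\nu(E)\,\varphi(E)\,[u(E)]_\delta\,dE .
\]
Here $\varphi\in C[-2,2]$ is odd and vanishes near $E=0$, $0<\delta<1/2$, and $[x]_\delta$ is the point of $[\delta,1-\delta]$ closest to $x$. We put
\[
\Gamma_U(\rho)=U(\rho^+)+U(\trho^+)-U(\rho^-)-U(\trho^-).
\]

\begin{proposition}\label{probe}\hfill
\begin{itemize}
\item[(i)] For every probe $U$, $|\Gamma_U(\rho)|\le C_U\sqrt{D(\rho)}$ for all symmetric $\rho$.
\item[(ii)] Given $\beta_*\in\R$ and $\epsilon>0$, there is a probe $U$ such that
\[
|\cP(\rho)-\Gamma_U(\rho)|\le\epsilon\sqrt{D(\rho)},\qquad\Bigl|2\,\frac{d}{d\beta}U(M_\beta)-\kappa(\beta)\Bigr|\le\epsilon,
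\]
for symmetric $\rho$ near $M_{\beta_*}$ and for $\beta$ near $\beta_*$.
\end{itemize}
\end{proposition}

\begin{proof}
(i) Since $U$ is Lipschitz continuous for $\|\cdot\|_\nu$, Proposition \ref{H} reduces the claim to a bound on $U(\rho^+)-U(\rho^-)$. If this bound fails along a sequence $\rho_n$, then $D(\rho_n)\to0$. By Lemma \ref{rigid} we may assume that $\rho_n\to M_\beta$. Finite $\beta$ is excluded by Lemma \ref{coerc}.

Let $\beta=+\infty$, and let $\varphi$ vanish on $[-E_0,E_0]$. Test $\Delta_{\rho_n}$ with $m_2=m_3=m_4=1$, and with $m_1$ the indicator function of
\[
{\mathcal Z}_n=\{E>E_0:\ \rho_n^-(E)>\delta\}.
\]
This gives
\[
\int_{{\mathcal Z}_n}\nu\,\bigl(\rho_n^-\,{\sf L}_n-\brho_n^-\,{\sf G}_n\bigr)\,dE\le C\sqrt{D(\rho_n)},
\]
where the loss and gain rates ${\sf L}_n,{\sf G}_n$ are integrals over the other three energies. They converge uniformly to the rates of the Fermi sea $M_\infty$. On $[E_0,2]$, the limiting gain rate is zero and the limiting loss rate is bounded below by a positive constant. Hence $\int_{{\mathcal Z}_n}\nu\le C\sqrt{D(\rho_n)}$ for large $n$.

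Negative energies are covered by symmetry, so $|U(\rho_n^-)-U(M_\infty)|\le C\sqrt{D(\rho_n)}$. The same holds for $\rho_n^+$, which is a contradiction. The case $\beta=-\infty$ is the same, with $\rho$ and $\brho$ exchanged.

(ii) Apply \eqref{fd} with $\beta=\beta(\rho)$. By Lemma \ref{coerc} and Proposition \ref{H}, both $\|\rho-M_\beta\|_\nu$ and $\|\trho-M_\beta\|_\nu$ are at most $C\sqrt D$. The remainder in \eqref{fd} is thus $o(\sqrt D)$ as $\rho\to M_{\beta_*}$.

The function $\psi_{\beta_*}/\nu$ is continuous and odd, so it can be approximated uniformly by functions $\varphi$ that vanish near $0$. Replacing $\psi_\beta$ by $\nu\varphi$ costs at most $C\|\psi_\beta/\nu-\varphi\|_\infty\sqrt D$. For small $\delta$ we have $|x-[x]_\delta|\le C\delta\,|x-M_\beta(E)|$ for all $x\in[0,1]$, with $C$ depending only on $\beta_*$. So the truncation costs at most $C\delta\sqrt D$. This proves the first inequality, and the second follows from \eqref{kpsi}.
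\end{proof}

\section{The heat equation}

We now let $N\to\infty$ in the kinetic equation. The macroscopic variables are $s=\tau/N^2$ and $X\in\T$, and reservoir $j$ occupies the cell $[(j-1)/N,j/N)$. We work on a bounded interval of times $s$. We write $D_j,\cP_j,\Gamma_j$ for the values of $D,\cP,\Gamma_U$ at $\rho_j(\tau)$. The energy of reservoir $j$ and the mean entropy are
\begin{align*}
e_j&=\int_0^1dy\int_0^\pi\frac{dk}{2\pi}\,E\,(r_j+l_j),\\
\Sigma_N&=\frac1N\sum_j\int_0^1dy\int_0^\pi\frac{dk}{2\pi}\,\bigl(\eta(r_j)+\eta(l_j)\bigr).
\end{align*}
By \eqref{kin} and Proposition \ref{H},
\begin{equation}\label{bal}
\frac{de_j}{d\tau}=\cP_{j-1}-\cP_j,\qquad\frac{d\Sigma_N}{d\tau}=\frac1{2\pi N}\sum_jD_j\ge0 .
\end{equation}
Since $0\le\Sigma_N\le\ln2$,
\begin{equation}\label{apriori}
\int_0^\infty ds\,\frac1N\sum_jN^2D_j\le2\pi\ln2 .
\end{equation}
Thus $N\sqrt{D_j}$, $N\cP_j$ and $N\Gamma_j$ are bounded in $L^2(ds\,dX)$.

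\subsection{Local equilibrium}

Let $\la\cdot\ra$ denote the average over $j$ and $s$. A bounded shift of $\tau$ changes the average of a bounded function by $O(N^{-2})$. Put $\beta_j(\tau)=\beta(\rho_j(\tau))$ and $\vartheta_j=\tanh\beta_j$.

\begin{lemma}\label{loc}
As $N\to\infty$, the averages of $|\vartheta_{j+1}-\vartheta_j|$, of $\|\rho_j-M_{\beta_j}\|_1+\|\trho_j-M_{\beta_j}\|_1$, and of
\[
\int_0^1dy\int_0^\pi dk\,\bigl(|r_j-M_{\beta_j}|+|l_j-M_{\beta_j}|\bigr)
\]
tend to zero.
\end{lemma}

\begin{proof}
The second statement follows from \eqref{apriori}, Lemma \ref{rigid} and Proposition \ref{H}. Free streaming means that
\[
\rho^-_{j+1}(\tau+1/v,E)=\trho^+_j(\tau,E).
\]
For $E\in[1,3/2]$, the value $M_\beta(E)$ determines $\tanh\beta$ in a uniformly continuous way, and $1/v$ is a smooth coordinate. Hence
\[
{\sf d}(u)=\la|\vartheta_{j+1}(\tau+u)-\vartheta_j(\tau)|\ra
\]
tends to zero in $L^1$ on an interval of values of $u$. We have
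\[
\la|\vartheta_j(\tau+u')-\vartheta_j(\tau)|\ra\le{\sf d}(u)+{\sf d}(u+u')+o(1).
\]
Averaging over $u$ shows that the left side tends to zero for each small $u'$. By the triangle inequality it does so for every $u'$. This gives the first statement. The third follows by dominated convergence, because
\[
r_j(\tau,y,E)=\rho_j^-\bigl(\tau+\tfrac{1-y}v,E\bigr),\qquad l_j(\tau,y,E)=\rho_{j-1}^+\bigl(\tau+\tfrac yv,E\bigr).\qedhere
\]
\end{proof}

\subsection{Proof of Theorem \ref{main}}

The properties of $\kappa$ have been proved in Section 5.3.

\medskip
{\bf Compactness}. Let $e^N$ equal $e_j$ on the $j$-th cell. Let $\fj^N$ be the piecewise linear function of $X$ with values $N\cP_j$ at $j/N$. By \eqref{bal},
\begin{equation}\label{div}
\partial_se^N+\partial_X\fj^N=0 .
\end{equation}
Given a probe $U$, let $V_j=U(\rho_j^-)+U(\trho_j^-)$ and
\[
P_j=\int_0^1dy\int\frac{\nu\varphi}v\,\bigl([r_j]_\delta-[l_j]_\delta\bigr)\,dE .
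\]
Any function of $r_j$ or $l_j$ solves the same transport equation as $r_j$ or $l_j$ itself. Therefore
\[
V_j-V_{j-1}=\Gamma_{j-1}-\frac{dP_j}{d\tau}.
\]
Let $V^N$ be the piecewise linear interpolation of the $V_j$. Let $P^N$ and $\Gamma^N$ equal $P_j$ and $\Gamma_{j-1}$ on the $j$-th cell. Then
\begin{equation}\label{curl}
\partial_XV^N+\partial_s(P^N/N)=N\Gamma^N .
\end{equation}
Here $P^N$ is bounded, and the right side is bounded in $L^2$.

Extend $e(\beta)$ continuously to $[-\infty,\infty]$, and define the continuous function $G_U$ by $G_U(e(\beta))=2U(M_\beta)$. By Lemma \ref{loc}, $V^N-G_U(e^N)\to0$ in $L^2$.

We use the div-curl lemma [Mu]. It states that if two sequences of vector fields converge weakly in $L^2$, and the divergence of the first and the curl of the second are precompact in $H^{-1}_{\rm loc}$, then their scalar product converges in distributions to the product of the limits. By \eqref{div} and \eqref{curl}, it applies to $(e^N,\fj^N)$ and $(V^N,-P^N/N)$. Along a subsequence we get
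\[
\text{w-}\!\lim\,e^NG_U(e^N)=\bigl(\text{w-}\!\lim\,e^N\bigr)\bigl(\text{w-}\!\lim\,G_U(e^N)\bigr).
\]
Fix $\varphi\ne0$ with $E\varphi(E)\ge0$, and let $\delta$ run through a sequence tending to zero. The functions $G_U$ are then non-decreasing, and together they separate points. Each has zero covariance with the identity function under the Young measure of $e^N$, so this measure is a point mass almost everywhere. Hence $e^N$ converges in $L^2$ to a limit ${\sf e}=e(\beta)$, where $\beta(s,X)\in[-\infty,\infty]$.

Passing to a further subsequence, let $\fj$ and ${\mathfrak d}$ be the weak $L^2$ limits of $\fj^N$ and $N\sqrt{D_{j-1}}$. By \eqref{div}, $e^N(s)\to{\sf e}(s)$ weakly for every $s$, and $\partial_s{\sf e}+\partial_X\fj=0$ with ${\sf e}(0)=e(\beta_0)$. By \eqref{curl}, for every probe,
\begin{equation}\label{grad}
\partial_XG_U({\sf e})=\text{w-}\!\lim\,N\Gamma^N\in L^2 .
\end{equation}
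The truncation of $\beta$ to any bounded interval is a Lipschitz function of $G_U({\sf e})$, for one of the monotone probes above. So it has an $X$-derivative in $L^2$, and $\partial_X\beta$ is defined almost everywhere on $\{|\beta|<\infty\}$.

\medskip
{\bf The current}. Fix $\beta_*\in\R$ and $\epsilon>0$, and take the probe of Proposition \ref{probe}(ii). Let $\Omega$ be the set of $(s,X)$ where $\beta$ lies in a sufficiently small interval around $\beta_*$. By Lemma \ref{loc}, $\rho_{j-1}$ converges to $M_\beta$ in measure. Hence
\[
|N\cP_{j-1}-N\Gamma_{j-1}|\le\epsilon N\sqrt{D_{j-1}}
\]
on $\Omega$, except on a set whose measure tends to zero. This set does not affect weak limits of sequences that are bounded in $L^2$. By \eqref{grad},
\[
|\fj-\kappa(\beta)\partial_X\beta|\le\epsilon\,\bigl({\mathfrak d}+|\partial_X\beta|\bigr)\qquad\text{a.e. on }\Omega .
\]
Cover $\R$ by countably many such intervals and let $\epsilon\to0$. This gives
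\begin{equation}\label{fourier}
\fj=\kappa(\beta)\,\partial_X\beta\qquad\text{a.e. on }\{|\beta|<\infty\}.
\end{equation}

\medskip
{\bf Zero temperature is not reached}. Let $\Theta$ be a convex $C^2$ function that vanishes on the smallest closed interval containing the range of $e(\beta_0)$, and is positive elsewhere. Choose it with $\Theta''=0$ near $e(\pm\infty)$. Then $\partial_X\Theta'({\sf e})\in L^2$. Put ${\sf e}(s)={\sf e}(0)$ and $\fj=0$ for $s<0$. By convexity, for $u>0$ and almost all $s>0$,
\begin{align*}
\int\bigl[\Theta({\sf e}(s))-\Theta({\sf e}(s-u))\bigr]dX&\le\int\Theta'({\sf e}(s))\,\bigl[{\sf e}(s)-{\sf e}(s-u)\bigr]dX\\
&=\int\partial_X\Theta'({\sf e}(s))\int_{s-u}^s\fj(s')\,ds'\,dX .
\end{align*}
Integrate over $s\in(0,s_1)$, divide by $u$ and let $u\to0$. By \eqref{fourier} and Lemma \ref{pos}, for almost all $s_1$,
\[
\int\Theta({\sf e}(s_1))\,dX\le\int_0^{s_1}\!\!\int\Theta''({\sf e})\,e'(\beta)\,\kappa(\beta)\,(\partial_X\beta)^2\,dX\,ds\le0 .
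\]
Thus $\inf\beta_0\le\beta\le\sup\beta_0$. So \eqref{fourier} holds almost everywhere, and $\beta$ is a weak solution of \eqref{heat}.

\medskip
{\bf Uniqueness}. The equation has the form $\partial_s{\sf e}=\partial_X^2\Phi({\sf e})$, where $\Phi'=-\kappa/e'$ is continuous and positive. The difference of two weak solutions has mean zero and satisfies
\[
\frac d{ds}\|{\sf e}_1-{\sf e}_2\|_{\dot H^{-1}}^2=-2\int({\sf e}_1-{\sf e}_2)\bigl(\Phi({\sf e}_1)-\Phi({\sf e}_2)\bigr)\,dX\le0 .
\]
So the solution is unique, and the whole sequence converges. The equation is uniformly parabolic on the range of the solution. By Nash's theorem [Na], bounded weak solutions of such equations are H\"older continuous for $s>0$.

\medskip
{\bf Proof of (i)}. By Lemma \ref{loc}, $\Sigma_N$ converges in $L^1(ds)$ to
\[
\Sigma(s)=\int dX\int_0^\pi\frac{dk}\pi\,\eta\bigl(M_{\beta(s,X)}\bigr).
\]
The functions $\Sigma_N$ are monotone, and $\Sigma$ is continuous for $s>0$. Hence they converge at every $s>0$.

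Fix such an $s$. Apply \eqref{relent} to $r_j$ and $l_j$, with $\beta=\beta(s,j/N)$, and average over $j$, $y$ and $k$. The left side involves the solution only through $\Sigma_N(s)$ and a linear functional of $e^N(s)$. Both converge to their values for $M_{\beta(s,X)}$, for which the left side vanishes. Thus
\[
\frac1N\sum_j\int_0^1dy\int_0^\pi dk\,\bigl(|r_j-M_{\beta(s,j/N)}|+|l_j-M_{\beta(s,j/N)}|\bigr)\to0
\]
at $\tau=sN^2$. The expectation of a local observable in a translation invariant quasi-free state is Lipschitz continuous for the $L^1$ norm of the momentum distribution. So (i) follows from Proposition \ref{kinetic}.

\medskip
{\bf Proof of (ii)}. By Proposition \ref{kinetic}, as $L\to\infty$ the mean of $\omega(\alpha_{\tau L}({\mathcal I}_{j,x}))$ over $x$ tends to
\[
\int_0^1dy\int\frac{dE}{2\pi}\,E\,(r_j-l_j)=\cP_j+\frac d{d\tau}\int_0^1y\,dy\int_0^\pi\frac{dk}{2\pi}\,E\,(r_j+l_j).
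\]
The equality follows from \eqref{kin} by an integration by parts in $y$. Multiply by $N$ and test against $\zeta$. The last term is $N^{-1}\partial_s$ of a bounded function, so it disappears as $N\to\infty$. The first converges weakly to $\fj=\kappa(\beta)\partial_X\beta$. This completes the proof of Theorem \ref{main}.\hfill$\square$

\end{document}
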